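\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\ve}{\varepsilon}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathbf P}

\title{A sum-product exponent greater than $4/3$ in prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every set $A$ of at most $\sqrt p$ residues modulo a prime $p$ satisfies
$\max(|A+A|,|A\cdot A|)\ge c(\ve)|A|^{170/127-\ve}$ for all $\ve>0$.
The exponent is greater than $4/3$. This strengthens the estimates of \cite{K}, \cite{MS} and \cite{L}.
\end{abstract}
\maketitle

Key words: sums and products, prime fields, incidences, multiplicative energy.

MSC: 11B30, 11B75, 11T30.

\section{Introduction}

Write $F$ for the field with a prime number $p$ of elements, and $F^*$ for its multiplicative group. For a nonempty set $A\subset F$ we study the sizes of
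\[
A+A:=\{a+b:a,b\in A\},\qquad A\cdot A:=\{ab:a,b\in A\}.
\]
Building on the work of J.~Bourgain, N.~Katz and T.~Tao \cite{BKT}, S.~V.~Konyagin \cite{K} showed that if $|A|<p^{1/2}$, then one of these sets has at least $c|A|^{1+\ve}$ elements, with an unspecified $\ve>0$. After many improvements, A.~Mohammadi and S.~Stevens \cite{MS} reached the exponent $5/4-\ve$. Recently M.~Lewko \cite[Theorem 1]{L} established the Szemer\'edi--Trotter theorem in positive characteristic; see also the independent work \cite{MX}.

\begin{theoremA}
The number of incidences between $m$ points and $l$ lines in $F^2$ is at most
\[
3(ml)^{2/3}+m+l+2ml/p.
\]
\end{theoremA}

From it he derived the exponent $52/41-\ve$ for $|A|\le p^{41/71}$ and the exponent $49/38-\ve$ for $|A|\le p^{1/3}$. Both are below $1.29$.

More is known for real numbers, where one can use the order. J.~Solymosi \cite{So} obtained the exponent $4/3-\ve$, S.~V.~Konyagin and I.~D.~Shkredov \cite{KS} passed $4/3$, and X.~Jia and J.~Shen \cite{JS} recently reached $1.338794$. In this paper we pass $4/3$ in $F$, in the whole range considered in \cite{K}.

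\begin{theorem}
If $A\subset F$ and $|A|\le p^{1/2}$, then for every $\ve>0$
\[
\max(|A+A|,|A\cdot A|)\ge c(\ve)|A|^{170/127-\ve}.
\]
\end{theorem}

For slightly smaller sets the exponent is larger.

\begin{theorem}
If $A\subset F$ and $|A|\le p^{12/25}$, then for every $\ve>0$
\[
\max(|A+A|,|A\cdot A|)\ge c(\ve)|A|^{146/109-\ve}.
\]
\end{theorem}

Here $170/127=1.33858\dots$ and $146/109=1.33944\dots$. The exponent in Theorem 1 cannot exceed $3/2$, as one sees by intersecting an arithmetic progression with a geometric one (see \cite{G}). We are not able to decide whether $3/2$ is the true value.

If $A$ is a finite subset of a field of characteristic zero, then for infinitely many $p$ there is a ring homomorphism $\mathbb Z[A]\to F$ which is injective on $A$ \cite{VWW}. So Theorem 2 has the following consequence.

\begin{corollary}
The inequality of Theorem 2 holds for all finite subsets of any field of characteristic zero.
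\end{corollary}

For $U,Z\subset F^*$ and $\lambda\in F^*$ put
\[
U_\lambda:=\{a\in U:\lambda a\in U\},\qquad
E^\times(U,Z):=\sum_\lambda|U_\lambda||Z_\lambda|,\qquad E^\times(U):=E^\times(U,U).
\]
Thus $E^\times(U,Z)$ counts the solutions of $az=a'z'$ with $a,a'\in U$ and $z,z'\in Z$. Let $E^+(V)$ count the solutions of $a+b=a'+b'$ in $V$. Our proofs depend on the quantity
\[
H(U,V):=\sum_{\lambda\in F^*}\ \sum_{a,a'\in U_\lambda}r(a-a')\,r(\lambda a-\lambda a'),
\]
where $r(x)$ is the number of representations of $x$ as a difference of two elements of $V$. Such sums occur as energies in the Heisenberg group; see \cite{Sh}.

The notation $x\ll y$ means $x\le Cy$, where $C$ always stands for an absolute constant. We put $n=|A|$, fix a small $\delta>0$, and write $x\lesssim y$ if $x\le C(\delta)n^{C\delta}y$. In the proofs $n$ is assumed to be large in terms of $\delta$.

\begin{theorem}
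Let $A\subset F^*$, $n=|A|\le p^{1/2}$, and $X\subset F$. Suppose that $a+b\in X$ for at least $n^{2-\delta}$ pairs $(a,b)\in A^2$. Then there are sets $U\subset V\subset A$ such that
\[
|U|\gtrsim n,\qquad H(U,V)\lesssim n^4,\qquad E^\times(U)\lesssim|X|^2.
\]
\end{theorem}

The last inequality is an analog of the energy bound in \cite{So}. We prove Theorem 3 by applying Theorem A to sets of frequencies. Then we follow the general plan of \cite{KS} and \cite{RS}: if the energy bound is nearly attained, then the sets $U_\lambda$ have additive structure, and this limits their multiplicative energy. In those papers the additive structure comes from the order of the real line. Here it comes from the estimate for $H(U,V)$.

\section{A variant of Lozanovskii's factorization and the proof of Theorem 3}

All lines below have a finite nonzero slope. Let $P=X\times Y\subset F^2$ be nonempty. We call a line $\ell$ \emph{poor} for $P$ if $6|P|/p<|\ell\cap P|\le6$. For a function $\varphi$ with $|\varphi|\le1_P$ put
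\[
D\varphi(\ell):=\sum_{z\in\ell}\varphi(z)-\frac1p\sum_{z\in F^2}\varphi(z).
\]
On poor lines $|D\varphi|\le7$.

\begin{lemma}
{\rm(a)} If $k\ge6\max(1,|P|/p)$, then the number of lines containing at least $k$ points of $P$ is $\ll|P|^2/k^3$.

{\rm(b)} The sum of $|D\varphi(\ell)|^3$ over the lines that are not poor is
\[
\ll|P|^2\log\bigl(2\min(|P|,p^2/|P|)\bigr).
\]
\end{lemma}

\begin{proof}
Theorem A bounds the number in (a) by $O(|P|^2/k^3+|P|/k)$. The second term can be omitted, since no line has more than $|P|^{1/2}$ points of $P$.

By Parseval's identity, $\sum_\ell|D\varphi(\ell)|^2\le p|P|$. Hence the lines with at most $6|P|/p$ points of $P$ contribute $O(|P|^2)$ in (b). On the other lines $|D\varphi(\ell)|\le2|\ell\cap P|$, and we apply (a) with dyadic $k$ between $6\max(1,|P|/p)$ and $|P|^{1/2}$.
\end{proof}

Next we need a simple regularization of the kind used in \cite{RS}.

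\begin{lemma}
Let $Z\subset A$. For $a\in V\subset Z$ let $d_V(a)\in[1,n^3]$ be nondecreasing in $V$. Put
\[
e(V):=\sum_{a\in V}d_V(a),\qquad V^*:=\{a\in V:d_V(a)\ge e(V)/(2|V|)\}.
\]
For any $t>0$ there is $V\subset Z$ such that $|Z\setminus V|\ll t\log n$ and either $V=\emptyset$ or $|V^*|\ge t$.
\end{lemma}

\begin{proof}
Start with $V=Z$. While $V\ne\emptyset$ and $|V^*|<t$, replace $V$ by $V\setminus V^*$. Each step at least halves $e(V)$, so there are $O(\log n)$ steps.
\end{proof}

Let $\hat f(\xi)=\sum_xf(x)e^{-2\pi ix\xi/p}$. Integrals and norms of functions of $\xi$ refer to the uniform probability measure on $F$. For real functions we write $(f\circ g)(x)=\sum_yf(x+y)g(y)$.

The following lemma is a form of Lozanovskii's factorization theorem. The idea of optimizing a product of coordinates is classical; see \cite{JR}.

\begin{lemma}
Let $L\ge1$. The set $A$ can be split into $O(1/\delta)$ classes with the following property. For each class $Z$ there are a number $\phi\ge|Z|^{1/3}$ and nonnegative functions $f,g,h,G$ on $F$ such that
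\[
f\ge1_Z,\qquad g\ge1_Z,\qquad \hat h\ge0,\qquad|\hat g|\le G+\hat h,
\]
and, with $\gamma=n/\phi$,
\begin{gather}
\|\hat f\|_{3/2}\le\phi,\qquad\|\hat f\|_3\le L^{1/3}\phi,\label{fn}\\
\|G\|_3\lesssim\gamma,\qquad\|\hat h\|_{3/2}\lesssim\gamma L^{-1/3},\qquad\|\hat h\|_1\lesssim\gamma L^{-2/3}.\label{gn}
\end{gather}
\end{lemma}

\begin{proof}
Consider the functional
\[
\tfrac12\|\hat f\|_{3/2}^2+\tfrac12L^{-2/3}\|\hat f\|_3^2-\sum_{a\in A}\log f(a)
\]
on nonnegative functions $f$ on $F$ that are positive on $A$. It tends to infinity if $f$ is unbounded or if some $f(a)$, $a\in A$, tends to zero. So it has a minimizer $f$. The gradient of the first two terms at $f$ is the real function $g$ with
\[
\hat g=\|\hat f\|_{3/2}^{1/2}|\hat f|^{-1/2}\hat f+c_0|\hat f|\hat f,\qquad c_0=L^{-2/3}/\|\hat f\|_3.
\]
(The right side is read as $0$ where $\hat f=0$.) Minimality gives $g\ge0$ and $fg=1_A$. Summing over $F$, we get
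\[
\|\hat f\|_{3/2}^2+L^{-2/3}\|\hat f\|_3^2=n.
\]
Put $G=\|\hat f\|_{3/2}^{1/2}|\hat f|^{1/2}$ and $h=c_0f\circ f$. Then $h\ge0$, $\hat h=c_0|\hat f|^2$, and
\[
\|G\|_3\le n^{1/2},\qquad\|\hat h\|_{3/2}\le L^{-1/3}n^{1/2},\qquad
\|\hat h\|_1\le c_0\|\hat f\|_3\|\hat f\|_{3/2}\le L^{-2/3}n^{1/2}.
\]
In particular $f\le n^{1/2}$ and $g\le2n^{1/2}$, so that $f\ge n^{-1/2}/2$ on $A$.

Split $A$ into classes on which $f$ varies by a factor of at most $n^\delta$. For a class $Z$ let $t=\min_Zf$. Divide $f$ by $t$, multiply $g,h,G$ by $n^\delta t$, and take $\phi=n^{1/2}/t$. The bound $\phi\ge|Z|^{1/3}$ follows from the Hausdorff--Young inequality.
\end{proof}

\begin{proof}[Proof of Theorem 3]
\emph{Step 1. The choice of $U$ and $V$.}
For each of the numbers $u=n^{1-j\delta}$, $0\le j\le1/\delta$, apply Lemma 3 with $L=n\sqrt u$. The common refinement of these partitions has at most $C(\delta)$ classes. To each class apply Lemma 2 with $t=n^{1-2\delta}$ and
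\[
d_V(a)=\sum_{b\in V}(1_V*1_V)(a+b),\qquad e(V)=E^+(V).
\]
At least half of the pairs with sum in $X$ survive. By the Cauchy--Schwarz inequality, some two of the resulting sets $V_1,V_2$, possibly equal, satisfy
\[
\bigl(E^+(V_1)E^+(V_2)\bigr)^{1/2}\ge\sum_x(1_{V_1}*1_{V_2})(x)^2\gtrsim n^4/|X|.
\]
Let $V$ be the one with the larger energy, and let $U=V^*$. Then
\[
|U|\gtrsim n,\qquad K:=n^4/E^+(V)\lesssim|X|.
\]

Fix one of the numbers $u$, let $L=n\sqrt u$, and put $\Lambda=\{\lambda:n^{-\delta}u<|U_\lambda|\le u\}$. Since $\sum|U_\lambda|\le n^2\le p$, we have
\begin{equation}\label{La}
|\Lambda|\lesssim n^2/u,\qquad|\Lambda|L^2\lesssim p^2.
\end{equation}
Define
\[
\HH(\rho,\rho'):=\sum_{\lambda\in\Lambda}\ \sum_{a,a'\in U_\lambda}\rho(a-a')\,\rho'(\lambda a-\lambda a').
\]
Then $H(U,V)$ is the sum of $\HH(r,r)$ over all $u$, where $r=1_V\circ1_V$. Likewise $E^\times(U)$ is the sum of $\HH(1,1)$.

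\smallskip
\emph{Step 2. A positivity argument.}
We claim that if $\rho\ge0$ and $\hat\rho\ge0$, then
\begin{equation}\label{pos}
\HH(1,\rho)\le4Kn^{-2}\HH(r,\rho),\qquad\HH(\rho,1)\le4Kn^{-2}\HH(\rho,r).
\end{equation}
Take the scalar product of $\sum_ac_a1_{a+V}$ with $1_V*1_V$. The Cauchy--Schwarz inequality gives
\[
\Bigl|\sum_{a\in U_\lambda}c_ad_V(a)\Bigr|^2\le E^+(V)\sum_{a,a'\in U_\lambda}c_a\bar c_{a'}\,r(a-a').
\]
Put $c_a=e^{2\pi i\lambda a\xi/p}$ and integrate against $\hat\rho(\xi)$. As $\rho\ge0$ and $d_V\ge E^+(V)/(2n)$ on $U$, we obtain the first inequality in \eqref{pos}. The second is proved in the same way, with $\lambda U_\lambda\subset U$ in place of $U_\lambda$.

In particular $\HH(1,1)\le16K^2n^{-4}\HH(r,r)$. So it remains to prove that $\HH(r,r)\lesssim n^4$.

\smallskip
\emph{Step 3. Lines in the plane of frequencies.}
Give each point of $\Omega=\Lambda\times F$ the mass $1/p$. For functions $\varphi,\varphi'$ on $F$ define functions on $\Omega$ by
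\[
T(\varphi,\varphi')(\lambda,s)=\int\varphi(s-\lambda\xi)\varphi'(\xi)\,d\xi,\qquad
T_0(\varphi,\varphi')=T(\varphi,\varphi')-\int\varphi\int\varphi'.
\]
Then $T(\hat\rho,\hat\rho')(\lambda,\cdot)$ is the Fourier transform of $x\mapsto\rho(x)\rho'(\lambda x)$. Passing to $T_0$ replaces the value at $x=0$ by zero. For $Q(\lambda,s):=\hat1_{U_\lambda}(s)$ we have
\[
\HH(\rho,\rho')=\int_\Omega|Q|^2\,T(\hat\rho,\hat\rho'),\qquad|Q|\le u,\qquad\|Q\|_2^2\le n^2,\qquad\|Q\|_3^3\le L^2.
\]

Suppose that $|\varphi|\le\tau1_\Gamma$ and $|\varphi'|\le\tau'1_{\Gamma'}$, where the sets $\Gamma,\Gamma'$ have measures $m,m'\ge n^{-30}$. Let $\Theta$ consist of those $(\lambda,s)\in\Omega$ for which the line $\xi_1+\lambda\xi_2=s$ is poor for $\Gamma\times\Gamma'$. Note that $T_0(\varphi,\varphi')$ is $p^{-1}D(\varphi\otimes\varphi')$ evaluated at this line. By Lemma 1(b),
\begin{equation}\label{rich}
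\|T_0(\varphi,\varphi')\|_{L^3(\Omega\setminus\Theta)}\lesssim\tau\tau'(mm')^{2/3}.
\end{equation}
By the definition of a poor line,
\begin{equation}\label{poor}
|T_0(\varphi,\varphi')|\ll\frac{\tau\tau'}p\ \text{ on }\Theta,\qquad
1_\Theta\le p\,T(1_\Gamma,1_{\Gamma'}),\qquad\int_\Omega1_\Theta\le|\Lambda|\,p\,mm'.
\end{equation}

\smallskip
\emph{Step 4. Majorants.}
Take $f,g,h,G,\phi$ from Lemma 3, for our $L$ and the class containing $V$. If $\phi>L^{1/3}$, replace $f$ by $1_U$ and $\phi$ by $L^{1/3}$. This increases $\gamma=n/\phi$, so \eqref{gn} remains true. In either case $f\ge1_U$ and $n^{1/3}\lesssim\phi\le L^{1/3}$. We claim that
\begin{equation}\label{Tf}
\|T_0(\hat f,\hat f)\|_3\lesssim\phi^2.
\end{equation}
If we have made the replacement, this is the bound $\|Q\|_3^3\le L^2$.

Otherwise we use \eqref{fn}. Split the range $n^{-10}\le|\hat f|\le n^{10}$ into dyadic level sets, and keep those of measure at least $n^{-30}$. As $\|\hat f\|_3\le n$, the rest of $\hat f$ has $L^{3/2}$ norm $O(n^{-8})$. By Young's inequality, applied for each $\lambda$, it contributes $O(1)$ to \eqref{Tf}. By \eqref{rich}, \eqref{poor}, \eqref{La} and \eqref{fn}, a pair of the level sets that we kept contributes
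\[
\lesssim\tau\tau'(mm')^{2/3}+\tau\tau'(mm')^{1/3}(|\Lambda|/p^2)^{1/3}\lesssim\phi^2.
\]
This proves \eqref{Tf}.

Now put
\[
\rho_0=r+nh,\qquad\rho=g\circ1_V+nh,\qquad H_0=\HH(\rho_0,\rho_0)+n^4.
\]
Then $0\le r\le\rho_0\le\rho$ and $\hat\rho_0\ge0$. Also $\rho_0(0)\lesssim n$, by \eqref{gn} and the bounds $\gamma\lesssim n^{2/3}$, $L\ge n$. So the terms of $\HH(\rho_0,\rho_0)$ with $a=a'$ contribute $\lesssim n^4$. The other terms contribute at most
\[
\sum_{\lambda\in\Lambda}\ \sum_{a'\in U_\lambda}\ \sum_{a\ne0,a'}f(a)f(\lambda a)\rho(a-a')\rho(\lambda a-\lambda a')
=\int_\Omega\overline{T_0(\hat f,\hat f)}\;Q\;T_0(\hat\rho,\hat\rho).
\]
We shall show that
\begin{equation}\label{goal}
\|Q\,T_0(\hat\rho,\hat\rho)\|_{3/2}\lesssim\gamma^2H_0^{1/2}.
\end{equation}
Together with \eqref{Tf} and H\"older's inequality this gives $H_0\lesssim n^4+n^2H_0^{1/2}$. Hence $\HH(r,r)\le H_0\lesssim n^4$, as required.

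\smallskip
\emph{Step 5. The proof of \eqref{goal}.}
We have
\begin{equation}\label{rho}
|\hat\rho|\le G|\hat1_V|+2n\hat h\le\hat\rho_0^{1/2}(G^2+4n\hat h)^{1/2}.
\end{equation}
Since $nL^{-1/3}\le\gamma$, the bounds \eqref{gn} give $\|G^2+4n\hat h\|_{3/2}\lesssim\gamma^2$. They also give $\|\hat\rho\|_{3/2}\lesssim n^2$.

Consider the frequencies at which $n^{-20}\le|\hat\rho|\le n^{20}$ and $n^{-30}\le\hat\rho_0\le n^{30}$. Split them into $O(\log^2n)$ sets $\Gamma$ on which
\[
\tau/2<|\hat\rho|\le\tau,\qquad v^2\le\hat\rho_0<2v^2,
\]
and keep the sets of measure $m\ge n^{-30}$. By the preceding bounds and $\int\hat\rho_0\lesssim n$, the rest of $\hat\rho$ has $L^1$ norm $\lesssim n^{-7}$. By Young's inequality it contributes $O(1)$ to \eqref{goal}. For each set that we kept,
\begin{equation}\label{lev}
v^2m\lesssim n,\qquad\tau m^{1/3}\lesssim\gamma v.
\end{equation}
Moreover, $\|\hat1_V\|_4=nK^{-1/4}$. So the first inequality in \eqref{rho} and H\"older's inequality, with $\frac23=\frac13+\frac14+\frac1{12}$, give
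\begin{equation}\label{y}
\tau m^{2/3}\lesssim\gamma nL^{-1/3}(1+y),\qquad y:=(L^4m/K^3)^{1/12}.
\end{equation}

Take two such sets $\Gamma,\Gamma'$ and write $S=T_0(\hat\rho1_\Gamma,\hat\rho1_{\Gamma'})$. It suffices to show that $\|QS\|_{3/2}\lesssim\gamma^2H_0^{1/2}$. We have $|S|\le\tau\tau'(T(1_\Gamma,1_{\Gamma'})+mm')$. Therefore, by \eqref{lev},
\[
\int_\Omega|Q|^2|S|\le\tau\tau'\bigl((vv')^{-2}H_0+n^2mm'\bigr)\lesssim\tau\tau'(vv')^{-2}H_0.
\]
Using H\"older's inequality, \eqref{rich} and \eqref{lev}, we find
\[
\|QS\|_{L^{3/2}(\Omega\setminus\Theta)}\le\Bigl(\int_\Omega|Q|^2|S|\Bigr)^{1/2}\|S\|_{L^3(\Omega\setminus\Theta)}^{1/2}
\lesssim\frac{\tau\tau'(mm')^{1/3}}{vv'}H_0^{1/2}\lesssim\gamma^2H_0^{1/2}.
\]

It remains to treat $\Theta$. We assume $m\le m'$, so that $y\le y'$; the other case is symmetric. If $y'\le1$, then \eqref{poor}, \eqref{y} and \eqref{La} give
\[
\|QS\|_{L^{3/2}(\Theta)}\ll u\,\frac{\tau\tau'}p\,(|\Lambda|pmm')^{2/3}
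\lesssim\gamma^2n^2\Bigl(\frac{u^3|\Lambda|^2}{pL^2}\Bigr)^{1/3}\lesssim\gamma^2n^2\le\gamma^2H_0^{1/2}.
\]
Let $y'>1$. The function whose Fourier transform is $1_\Gamma$ is bounded by $m$ in modulus. So \eqref{poor} and \eqref{pos} imply
\[
\int_\Theta|Q|^2\le\frac p{v'^2}\int_\Omega|Q|^2\,T(1_\Gamma,\hat\rho_0)\le\frac{pm}{v'^2}\,\HH(1,\rho_0)\le\frac{4pmK}{v'^2n^2}\,H_0.
\]
Consequently, by \eqref{y}, \eqref{lev} and \eqref{La},
\begin{align*}
\|QS\|_{L^{3/2}(\Theta)}
&\ll\frac{\tau\tau'}p(|\Lambda|pmm')^{1/6}\Bigl(\int_\Theta|Q|^2\Bigr)^{1/2}\\
&\ll\tau m^{2/3}\cdot\frac{\tau'm'^{1/6}}{v'}\cdot\Bigl(\frac{|\Lambda|}{p^2}\Bigr)^{1/6}\frac{(KH_0)^{1/2}}n
\lesssim\frac{1+y}{y'^2}\,\gamma^2H_0^{1/2}.
\end{align*}
Since $1+y\le2y'^2$, this proves \eqref{goal} and Theorem 3.
\end{proof}

\section{Further lemmas}

We begin with the incidence count of G.~Elekes \cite{E}.

\begin{lemma}
Let $X,X'\subset F$ and $Y,Y'\subset F^*$, and suppose that $M:=|X||X'||Y||Y'|\le p^3$. Then the equation $y=y'(x-x')$ has $O(M^{2/3})$ solutions in these sets.
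\end{lemma}

\begin{proof}
We are counting incidences between $m=|X||Y|$ points and $l=|X'||Y'|$ lines. Theorem A suffices if $m\le l^2$ and $l\le m^2$. In the other cases we use that each line contains at most $m^{1/2}$ of the points, and each point lies on at most $l^{1/2}$ of the lines.
\end{proof}

From now on $A\subset F^*$, $n=|A|\le p^{1/2}$, and
\[
\Sigma:=A+A,\qquad\Pi:=A\cdot A,\qquad N:=\max(|\Sigma|,|\Pi|),\qquad\Delta:=N^3/n^4.
\]
We suppose that $N\le n^{1.34}$, so that $\Delta\le n^{0.02}$. In Lemmas 5 and 6, $U\subset V\subset A$ are sets with
\begin{equation}\label{UV}
|U|\gtrsim n,\qquad H(U,V)\lesssim n^4.
\end{equation}
Put $B=V\times V$ and $P_\lambda=\{(a,\lambda a):a\in U_\lambda\}\subset B$. Then
\begin{equation}\label{Hconv}
H(U,V)=\sum_\lambda\sum_{z\in\Sigma^2}(1_B*1_{P_\lambda})(z)^2,
\end{equation}
where $\Sigma^2=\Sigma\times\Sigma$.

\begin{lemma}
Let $X\subset F$, $|X|\le n^3$, and $Z\subset\Sigma\setminus\{0\}$. Suppose that $|(s+V)\cap X|\gtrsim n$ for all $s\in Z$. Then
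\[
E^\times(U,Z)\lesssim N^{2/3}|X|^{4/3}.
\]
\end{lemma}

\begin{proof}
We may assume $Z\ne\emptyset$, so $|X|\gtrsim n$. Put $f(s)=|(s+V)\cap X|/|V|$ and $f_0=f-|X|/p$. Then $1_Z\lesssim f$ and $\sum f=|X|$, whence $|Z|\lesssim|X|$. We have
\[
E^\times(U,Z)\lesssim\sum_\lambda|U_\lambda|\sum_{s\in Z}f(\lambda s).
\]
Expand the right side in multiplicative characters. The principal character contributes at most $n^2|Z||X|/(p-1)\lesssim N^{2/3}|X|^{4/3}$. For the other characters $f$ may be replaced by $f_0$. By the Cauchy--Schwarz inequality they contribute at most $(E^\times(U,Z)J)^{1/2}$, where
\[
J=\sum_\lambda|U_\lambda|\sum_{s\in F}f_0(s)f_0(\lambda s).
\]
(We have added the nonnegative terms with $s=0$.) So it is enough to prove that $J\lesssim N^{2/3}|X|^{4/3}$.

For a line $\ell$ of slope $\lambda$ let $w(\ell)=|U_\lambda||B\cap\ell|/|B|$. Then
\[
J=\sum_\ell w(\ell)\,D1_{X\times X}(\ell),\qquad\sum_\ell w(\ell)\le n^2.
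\]
By Lemma 1(b) and H\"older's inequality,
\[
J\lesssim n^2+|X|^{4/3}\Bigl(\sum_\ell w(\ell)^{3/2}\Bigr)^{2/3}.
\]
It remains to show that $\sum w^{3/2}\lesssim N$. Let $k_\ell=|\ell\cap\Sigma^2|$ and $H_\ell=\sum_{z\in\ell}(1_B*1_{P_\lambda})(z)^2$. Then $\sum H_\ell\lesssim n^4$ by \eqref{Hconv}, and
\[
w(\ell)=|B|^{-1}\sum_{z\in\ell}(1_B*1_{P_\lambda})(z)\lesssim n^{-2}(k_\ell H_\ell)^{1/2}.
\]
Over the lines with $k_\ell\le6N^2/n^2$ we have
\[
\sum w^{3/2}\le\Bigl(\sum w\Bigr)^{1/2}\Bigl(\sum w^2\Bigr)^{1/2}\lesssim n\cdot N/n=N.
\]
Lemma 1(a) applies to the other lines, because $n^2\le p$. Over them $\sum k_\ell^3\lesssim N^4$, and so
\[
\sum w^{3/2}\lesssim n^{-3}\Bigl(\sum k_\ell^3\Bigr)^{1/4}\Bigl(\sum H_\ell\Bigr)^{3/4}\lesssim N.\qedhere
\]
\end{proof}

When $\Delta$ is small, \eqref{UV} says that $B+P_\lambda$ fills a large part of $\Sigma^2$ for many $\lambda$. We shall use this twice, to show that many points of $B+P_\lambda+P_\lambda$ are popular in $B+\Sigma^2$.

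Let $\alpha$ and $\beta$ be the uniform distributions on $V$ and $B$, and put
\[
\psi=\alpha*1_\Sigma,\qquad\text{so that}\quad0\le\psi\le1,\quad\sum_s\psi(s)\le N.
\]
Call $s$ \emph{rare} if $(\alpha*\alpha)(s)<|U|/(1000|V|N)$. At most a fraction $1/1000$ of the pairs in $U\times V$ have a rare sum. Deleting at most a tenth of $U$, which preserves \eqref{UV}, we can therefore arrange that
\begin{equation}\label{rare}
\text{for each $a\in U$, the sum $a+c$ is rare for at most $|V|/100$ elements $c\in V$.}
\end{equation}
Put $E=E^\times(U)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{E}
E\gtrsim n^4/N=N^2/\Delta.
\end{equation}
For a given $\lambda$ with $U_\lambda\ne\emptyset$, let $b\in B$ and $x,x'\in P_\lambda$ be independent uniformly distributed points. Denote the law of $x$ by $\pi$. We use the following random points and their laws:
\[
z=b+x,\quad\nu=\beta*\pi;\qquad y=x+x',\quad\pi_2=\pi*\pi;\qquad w=b+y,\quad\omega=\beta*\pi_2.
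\]
We write $s\sim t$ if $t\le s<2t$.

\begin{lemma}
Assume \eqref{UV} and \eqref{rare}. There are a set $\Lambda\subset F^*$ and positive numbers $u,k,W,\tau_1,\tau_2$ with the following properties.

{\rm(a)} $|U_\lambda|\sim u$ for $\lambda\in\Lambda$, and $|\Lambda|u^2\gtrsim E$, $u\gtrsim n^2/N$.

{\rm(b)} Let $X_i=\{s:\psi(s)\sim\tau_i\}$. For each $\lambda\in\Lambda$ the event
\[
\mathcal C=\{\pi_2(y)\sim1/k,\ \ \omega(w)\sim1/W,\ \ w\in X_1\times X_2\}
\]
has probability $\gtrsim1$.

{\rm(c)} With $\tau=\tau_1\tau_2$ and $\kappa=k/u$,
\[
\tau^{-1}\lesssim\kappa\Delta^{3/2},\qquad W\gtrsim E\tau^{-1}\Delta^{-3/2}.
\]
\end{lemma}

\begin{proof}
A dyadic decomposition gives $\Lambda$ and $u$ as in (a); the last bound there follows from $|\Lambda|u\le n^2$ and \eqref{E}. By \eqref{Hconv}, after deleting at most half of $\Lambda$ we have
\[
\sum_{s\in F^2}\nu(s)^2\lesssim1/E\qquad(\lambda\in\Lambda).
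\]
Fix $\lambda\in\Lambda$ and let $\sigma=\beta*\beta$. By \eqref{rare} and Markov's inequality, with probability at least $0.9$ we have both $\sigma(z)\gtrsim N^{-2}$ and $\nu(z)\lesssim1/E$. Hence there are a number $\nu_0\lesssim1/E$ and a set $Y$ with $\nu(Y)\gg1/\log n$, on which $\nu\sim\nu_0$ and $\sigma\gtrsim N^{-2}$. Then
\begin{equation}\label{R}
R:=\max_Y\nu/\sigma\lesssim N^2\nu_0\lesssim\Delta.
\end{equation}

Given $b,x,x'$, choose $(b_1,b_2)\in B\times B$ uniformly among the solutions of $b_1+b_2=z$. Put $z'=b_2+x'$. Thus
\[
w=b_1+z',\qquad z'\in\Sigma^2.
\]
Restricted to the event $z\in Y$, the law of $(b_1,b_2)$ is symmetric and is at most $R\,\beta\otimes\beta$. Let $\mu$ be its marginal, and let $B'=\{\mu>n^\delta R^{1/2}\beta\}$. Then $\beta(B')\le n^{-\delta}R^{-1/2}$, and so
\[
\PP(z\in Y,\ b_1\in B',\ b_2\in B')\le n^{-2\delta}.
\]
By symmetry, the event $\mathcal A=\{z\in Y,\ b_2\notin B'\}$ has probability $\gg1/\log n$. The point $x'$ is independent of $(b_1,b_2)$. So the law of $z'$ restricted to $\mathcal A$ is at most $n^\delta R^{1/2}\nu$. Outside a part of $\mathcal A$ of probability at most $n^{-\delta}$, we therefore have
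\begin{equation}\label{zp}
\nu(z')\le n^{2\delta}R^{1/2}\sum_s\nu(s)^2\lesssim R^{1/2}/E.
\end{equation}

Next we use a pointwise form of an entropy inequality from \cite{KV}. The triple $(w,b,x')$ determines $x$. Hence the expectation of $|P_\lambda|\nu(z)\pi_2(y)/\omega(w)$ is at most
\[
\sum_{s:\,\omega(s)>0}\frac1{\omega(s)}\Bigl(\sum_b\beta(b)\pi_2(s-b)\Bigr)\Bigl(\sum_{x'}\pi(x')\nu(s-x')\Bigr)=\sum_s\omega(s)=1.
\]
So, outside an event of probability at most $n^{-\delta}$,
\begin{equation}\label{KV}
\omega(w)\ge n^{-\delta}u\,\nu(z)\,\pi_2(y).
\end{equation}

Let $\mathcal B$ be the part of $\mathcal A$ where \eqref{zp} and \eqref{KV} hold. Then $\PP(\mathcal B)\gg1/\log n$. The law of $(b_1,z')$ restricted to $z\in Y$ is at most $R\,\beta\otimes\nu$. Therefore, by \eqref{zp}, for each $s=(s_1,s_2)$
\begin{equation}\label{law}
\PP(\mathcal B,\ w=s)\lesssim R^{3/2}E^{-1}(\beta*1_{\Sigma^2})(s)=R^{3/2}E^{-1}\psi(s_1)\psi(s_2).
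\end{equation}
The nonzero values of $\pi_2,\omega,\psi$ lie in $[n^{-4},1]$. So we can choose powers of two $k,W,\tau_1,\tau_2$ for which $\PP(\mathcal B\cap\mathcal C)\gtrsim1$. On $\mathcal C$ the point $w$ takes at most $W$ values. Thus \eqref{law} and \eqref{KV} give
\[
1\lesssim WR^{3/2}\tau/E,\qquad W\lesssim\kappa/\nu_0.
\]
By \eqref{R}, the first of these inequalities gives the bound for $W$ in (c), and the second gives $WR\lesssim\kappa N^2$. Hence $\tau^{-1}\lesssim\kappa N^2R^{1/2}/E\lesssim\kappa\Delta^{3/2}$.

Finally, we pass to a subset of $\Lambda$ of relative size $\gg\log^{-4}n$ on which $k,W,\tau_1,\tau_2$ do not depend on $\lambda$.
\end{proof}

Put $\theta=5$ if $n\le p^{12/25}$, and $\theta=6$ otherwise.

\begin{lemma}
Let $A'\subset A$ and $|A'|\ge n^{1-\delta}$. Then
\begin{equation}\label{mult}
E^\times(A',\Pi)\gtrsim n^2N\Delta^{-\theta-1/2}.
\end{equation}
Also, there is a nonempty set $X\subset F$ with $|X|\le n^{3/2}$ such that
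\begin{equation}\label{add}
|\{(x,s)\in X\times\Sigma:x-s\in A'\}|\gtrsim n|X|^{2/3}\bigl(N\Delta^{-\theta-3/2}\bigr)^{1/3}.
\end{equation}
\end{lemma}

\begin{proof}
Theorem 3, applied to $A'$ and $\Sigma$, gives $U\subset V\subset A'$ satisfying \eqref{UV}. We arrange \eqref{rare} and apply Lemma 6. Note that $k\ge u\gtrsim n^{0.66}$. Put $M=|X_1||X_2|$. Since $|X_i|\le N/\tau_i$,
\begin{equation}\label{Mup}
M\le N^2/\tau\lesssim N^2\kappa\Delta^{3/2}.
\end{equation}
We first prove that
\begin{equation}\label{key}
\kappa\lesssim\Delta^\theta,\qquad\tau^3M\gtrsim N^2\Delta^{-2\theta-3}.
\end{equation}

\emph{Case 1: $\theta=6$.}
Fix $\lambda\in\Lambda$. The values of $y$ with $\PP(\mathcal C\mid y)\ge\PP(\mathcal C)/2$ have total probability $\gtrsim1$, and each has probability less than $2/k$. So there are $\gtrsim k$ nonzero values of this kind. They have the form $(s,\lambda s)$. As $b$ is independent of $y$, they lie in $Z_1\times Z_2$, where
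\[
Z_i=\{s\in\Sigma\setminus\{0\}:|(s+V)\cap X_i|\ge n^{1-C\delta}\}
\]
with a suitable $C$. By the Cauchy--Schwarz inequality and Lemma 5,
\[
E\kappa\lesssim\sum_\lambda|U_\lambda|\,|Z_1\cap\lambda^{-1}Z_2|
\le\bigl(E^\times(U,Z_1)E^\times(U,Z_2)\bigr)^{1/2}\lesssim(NM)^{2/3}.
\]
In view of \eqref{E}, this means that $M\gtrsim N^2(\kappa/\Delta)^{3/2}$. Comparing with \eqref{Mup} we get $\kappa\lesssim\Delta^6$. By Lemma 6(c),
\[
\tau^3M\gtrsim N^2\kappa^{-3/2}\Delta^{-6}\gtrsim N^2\Delta^{-15}.
\]

\emph{Case 2: $\theta=5$.}
Fix $\lambda\in\Lambda$ and consider the points $b$ with $\PP(\mathcal C\mid b)\ge\PP(\mathcal C)/2$. The line of slope $\lambda$ through such a point contains $\gtrsim k$ points of $X_1\times X_2$. These points $b$ account for at least half of the probability of $\mathcal C$, and $\omega(w)<2/W$ on $\mathcal C$. So the lines in question cover $\gtrsim W$ points of $X_1\times X_2$. By \eqref{Mup},
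\[
\frac M{pk}\lesssim\frac{N^2\Delta^{3/2}}{pu}\lesssim\frac{n^2\Delta^{5/2}}p\le n^{2.05-25/12}=n^{-1/30}.
\]
Thus Lemma 1(a) applies to these lines. Counting the incidences for all $\lambda\in\Lambda$ together, we get $|\Lambda|W\lesssim M^2/k^2$. Therefore, by Lemma 6 and \eqref{E},
\[
M^2\gtrsim EW\kappa^2\gtrsim N^4\kappa^2\tau^{-1}\Delta^{-7/2}.
\]
Now \eqref{Mup} gives $\kappa^2\lesssim\Delta^{7/2}/\tau\lesssim\kappa\Delta^5$, that is, $\kappa\lesssim\Delta^5$. Also
\[
\tau^3M\gtrsim N^2\kappa\,\tau^{5/2}\Delta^{-7/4}\gtrsim N^2\kappa^{-3/2}\Delta^{-11/2}\gtrsim N^2\Delta^{-13}.
\]
So \eqref{key} holds in both cases.

By \eqref{key}, there is $i$ with $\tau_i^3|X_i|\gtrsim N\Delta^{-\theta-3/2}$. Take $X=X_i$. The left side of \eqref{add} is at least $|V|\tau_i|X_i|$, which proves \eqref{add}. Moreover,
\[
|X|\le N/\tau\lesssim N\Delta^{\theta+3/2}\le n^{1.49}.
\]

We turn to \eqref{mult}. For $\lambda\in\Lambda$, the point $y$ takes at most $k$ values on $\mathcal C$. So $\gtrsim u^2$ pairs of elements of $U_\lambda$ have their sums in a set of size at most $k$. Since $u\ge n^{1/2}$, we can apply Theorem 3 to $U_\lambda$, with $C\delta$ in place of $\delta$. We get a set $Z\subset U_\lambda$ with $|Z|\gtrsim u$ and $E^\times(Z)\lesssim k^2$. Now we use the inclusion $U\cdot U_\lambda\subset\Pi_\lambda$ of N.~Katz and P.~Koester \cite{KK}. It gives
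\[
|\Pi_\lambda|\ge|U\cdot Z|\ge\frac{|U|^2|Z|^2}{(E\cdot E^\times(Z))^{1/2}}\gtrsim\frac{n^2u}{E^{1/2}\kappa}.
\]
Multiplying by $|U_\lambda|$ and summing over $\Lambda$, we obtain $E^\times(U,\Pi)\gtrsim n^2E^{1/2}/\kappa$. By \eqref{E} and \eqref{key} this implies \eqref{mult}.
\end{proof}

\section{Proofs of Theorems 1 and 2}

We may delete $0$ from $A$. We may also assume $N\le n^{1.34}$, since both exponents are smaller than $1.34$. So the results of \S3 are available.

Apply Lemma 2 to $A$, with $t=n^{1-\delta}$ and
\[
d_V(a)=|\{(a',g,g')\in V\times\Pi\times\Pi:ag=a'g'\}|.
\]
We get sets $V^*\subset V\subset A$ with $|V^*|\ge n^{1-\delta}$. By \eqref{mult},
\begin{equation}\label{e}
e:=E^\times(V,\Pi)\gtrsim n^2N\Delta^{-\theta-1/2}.
\end{equation}
Let $q(y)$ be the number of representations of $y$ as a product of an element of $V$ and an element of $\Pi$. Then $\sum q^2=e$, and
\[
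\sum_{g\in\Pi}q(ag)=d_V(a)\ge\frac e{2n}\qquad(a\in V^*).
\]
The terms with $q(ag)<t_0:=e/(4nN)$ contribute at most $e/(4n)$ to this sum. For $t=2^jt_0$, $j\ge0$, put $Y_t=\{y:q(y)\sim t\}$. Then
\[
|Y_t|\le e/t^2\ll n^2N^2/e\lesssim N\Delta^{\theta+1/2}\le n^{1.47}.
\]

Let $X$ be the set given by Lemma 7 for $A'=V^*$, and let $I$ be the left side of \eqref{add}. Each of the sets $X,\Sigma,Y_t,\Pi$ has at most $n^{3/2}$ elements, and $n^6\le p^3$. So Lemma 4 yields
\begin{align*}
\frac e{4n}\,I
&\le\sum_t2t\,|\{(x,s,y,g)\in X\times\Sigma\times Y_t\times\Pi:y=g(x-s)\}|\\
&\ll\sum_tt\,\bigl(|X|N^2e/t^2\bigr)^{2/3}\ll|X|^{2/3}N^{4/3}(enN)^{1/3}.
\end{align*}
We insert \eqref{add} and take cubes. This gives $e^2\lesssim nN^4\Delta^{\theta+3/2}$. By \eqref{e},
\[
n^3\lesssim N^2\Delta^{3\theta+5/2}.
\]
Recalling that $\Delta=N^3/n^4$ and squaring, we arrive at
\[
N^{18\theta+19}\gtrsim n^{24\theta+26}.
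\]
For $\theta=6$ this reads $N^{127}\gtrsim n^{170}$. For $\theta=5$ it reads $N^{109}\gtrsim n^{146}$, which is stronger. Since $\delta$ is arbitrarily small, Theorems 1 and 2 are proved.\qed

\end{document}
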